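\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\type{\operatorname{type}}
\def\osc{\operatorname{osc}}
\newcommand\norm[1]{\left\lVert#1\right\rVert}

\begin{document}
\title{Sharp off-diagonal asymptotics for anomalous diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two-sided sub-Gaussian estimates determine the exponent in the heat kernel only up to a constant factor.
We show that a version of Davies' method determines it up to a factor $1+o(1)$, for every diffusion on a geodesic doubling space that satisfies such estimates.
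The answer is a min-max formula in a family of scale-dependent intrinsic metrics.
As an application we prove a log-periodic Varadhan formula, and a Schilder theorem along geometric sequences of times, for Brownian motion on every planar Sierpi\'nski carpet, with an almost periodic version in higher dimensions.
We also exhibit carpets on which the Varadhan limit fails to exist for every pair of distinct points.
\end{abstract}
\maketitle

\section{Introduction}
On a complete Riemannian manifold, Varadhan's formula $4t\log p_t(x,y)\to-d(x,y)^2$ identifies the exponential decay of the heat kernel \cite{Var}.
Davies devised his perturbed semigroups in order to prove upper bounds with this constant \cite{Dav}; see also \cite{CKS}.
The distance that his method produces is the intrinsic metric of the Dirichlet form, and it governs Gaussian short time asymptotics in great generality \cite{Nor,HR}.

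For an anomalous diffusion, with walk dimension $\beta>2$, the quantity $t\log p_t(x,y)$ tends to zero and the relevant one is $t^{1/(\beta-1)}\log p_t(x,y)$.
Two-sided estimates of this order are well understood \cite{BB,BBK,EB}, but they have different constants in the two exponentials.
Exact asymptotics are known on some finitely ramified fractals.
Kumagai \cite{Kum} found a Varadhan formula with log-periodic oscillations on a class that includes the Sierpi\'nski gasket, Ben Arous and Kumagai \cite{BK} proved a Schilder theorem on the gasket, and Noda \cite{Nod} studied scale irregular gaskets. See \cite[Section 2]{ACK} for a survey.
In these examples a path must travel through finite sets of cut points. To our knowledge, the following have been missing:
\begin{enumerate}[(a)]
\item A formula for the exact exponent of a general anomalous diffusion, and a substitute for the intrinsic metric.
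\item A Varadhan formula or a Schilder theorem on the Sierpi\'nski carpet.
\end{enumerate}
This paper supplies both.

We first describe the approach. Davies' method estimates $e^{\psi}P_te^{-\psi}$ and then optimizes over $\psi$.
Classically one requires the energy measure to satisfy $\Gamma(\psi,\psi)\le\lambda\mu$.
When $\beta>2$, energy measures are singular \cite{KM} and only constants qualify.
Murugan and Saloff-Coste \cite{MS} observed that it is enough to control $\Gamma(\psi,\psi)$ in the sense of quadratic forms.
They took $\psi$ to be a multiple of a cutoff function of Andres and Barlow \cite{AB}, and obtained the sub-Gaussian upper bound with an unspecified constant; see also \cite{HL}.
Here we optimize over \emph{all} $\psi$ satisfying a form inequality, which gives a distance $\rho_\lambda$ for each $\lambda>0$.
Two difficulties arise. First, $\rho_\lambda$ is not homogeneous in $\lambda$, so the best route from $x$ to $y$ may depend on the time available, and $\lambda$ has to be optimized separately on each route.
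Second, on a carpet no finite recursion is available to show that $\rho_\lambda$ has a scaling limit.

We now fix the setting; see \cite{FOT} for background.
Let $(M,d)$ be a complete, locally compact, geodesic metric space, and let $\mu$ be a Radon measure of full support.
We write $V(x,r)=\mu(B(x,r))$ and assume that
\begin{equation}\label{vd}\tag*{$\operatorname{VD}$}
V(x,2r)\le CV(x,r)\qquad\text{for all }x\in M,\ r>0 .
\end{equation}
Let $(\E,\F)$ be a strongly local, regular Dirichlet form on $L^2(M,\mu)$, with semigroup $(P_t)$ and energy measure $\Gamma$, normalized by $\E(f,f)=\Gamma(f,f)(M)$.
We put $\F_b=\F\cap L^\infty$ and always use quasi-continuous versions. Fix $\beta\ge2$ and let
\[
\Phi(t,r)=\left(r^\beta/t\right)^{1/(\beta-1)} .
\]
We assume that $P_t$ has a continuous kernel which satisfies, for all $t>0$ and $x,y\in M$,
\begin{equation}\label{sg}\tag*{$\operatorname{SG}(\beta)$}
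\frac{c\,e^{-C\Phi(t,d(x,y))}}{V(x,t^{1/\beta})}\le p_t(x,y)\le\frac{C\,e^{-c\Phi(t,d(x,y))}}{V(x,t^{1/\beta})} .
\end{equation}
It is standard (see \cite{Bar,GT}) that the associated diffusion $(X_t,\PP_x)$ is then conservative, can be started at every point, and satisfies
\begin{equation}\label{e-exit}
\PP_x\Big(\sup_{s\le t}d(x,X_s)>r\Big)\le Ce^{-c\Phi(t,r)} .
\end{equation}

\begin{definition}\label{d-rho}
Let $\lambda>0$. A function $\psi\in\F_b$ is \emph{$\lambda$-admissible} if
\begin{equation}\label{e-adm}
\int_Mf^2\,d\Gamma(\psi,\psi)\le\E(f,f)+\lambda\norm f_2^2\qquad\text{for all }f\in\F_b .
\end{equation}
Writing $\psi_B$ for the $\mu$-average of $\psi$ over $B$, we set
\[
\rho_\lambda(x,y)=\sup\left\{\psi_{B(x,\lambda^{-1/\beta})}-\psi_{B(y,\lambda^{-1/\beta})}:\ \psi\text{ is $\lambda$-admissible}\right\}.
\]
\end{definition}
The function $\rho_\lambda$ is symmetric and satisfies the triangle inequality.
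We use averages because, by Hardy's inequality, \eqref{e-adm} does not control point values even in $\R^3$.

\begin{definition}
A \emph{$\delta$-chain} from $x$ to $y$ is a finite sequence $x=x_0,\dots,x_n=y$ with $d(x_{i-1},x_i)\le\delta$ for all $i$. The \emph{action} at mesh $\delta$ is
\[
A^\delta_t(x,y)=\inf_{\delta\text{-chains}}\ \sup_{\lambda>0}\ \Big(\sum_{i=1}^n\rho_\lambda(x_{i-1},x_i)-\lambda t\Big).
\]
\end{definition}

Our first result gives upper and lower bounds with the same exponent.

\begin{theorem}\label{t-main}
Assume \ref{vd} and \ref{sg}. There exists $C>0$ such that, whenever $N:=\Phi(t,d(x,y))\ge3$, $1\le m\le\sqrt N$ and $\delta=d(x,y)/m$,
\[
\Big|\log\big(V(x,t^{1/\beta})\,p_t(x,y)\big)+A^\delta_t(x,y)\Big|\le C\Big(\frac Nm+m\log N\Big).
\]
\end{theorem}
For large $N$ the logarithm is comparable to $-N$, while the choice $m=\sqrt{N/\log N}$ makes the error $O(\sqrt{N\log N})$.
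No self-similarity is assumed, and the estimate is uniform over short and long times.

To pass to the short time limit, call $N_k\to\infty$ a \emph{scaling sequence} if
\[
D_\lambda(x,y):=\lim_{k\to\infty}N_k^{-1}\rho_{\lambda N_k^\beta}(x,y)
\]
exists for all $\lambda>0$ and $x,y\in M$.
We write $\ell_\lambda(\gamma)$ and $|\dot\gamma|_\lambda$ for the length and the metric speed of a curve $\gamma$ with respect to $D_\lambda$.

\begin{theorem}\label{t-ldp}
Assume \ref{vd} and \ref{sg}. Every sequence tending to infinity contains a scaling sequence.
If $(N_k)$ is a scaling sequence and $\varepsilon_k=N_k^{1-\beta}$, then the following hold.
\begin{enumerate}[\upshape(a)]
\item Locally uniformly in $(t,x,y)\in(0,\infty)\times M\times M$,
\[
-N_k^{-1}\log p_{\varepsilon_kt}(x,y)\longrightarrow J_t(x,y):=\inf_\gamma\,\sup_{\lambda>0}\big(\ell_\lambda(\gamma)-\lambda t\big),
\]
where $\gamma$ ranges over rectifiable curves from $x$ to $y$.
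\item Each $D_\lambda$ is a geodesic metric comparable to $\lambda^{1/\beta}d$, and $D_\lambda=\inf_{t>0}(J_t+\lambda t)$.
\item Under $\PP_x$, the processes $(X_{\varepsilon_ks})_{0\le s\le1}$ satisfy the large deviation principle in $C([0,1];M)$ with speed $N_k$. The rate function is good, and equals
\[
I(\gamma)=\int_0^1\sup_{\lambda>0}\big(|\dot\gamma|_\lambda(s)-\lambda\big)\,ds
\]
if $\gamma$ is absolutely continuous with $\gamma(0)=x$, and $+\infty$ otherwise.
\end{enumerate}
\end{theorem}

We next identify scaling sequences on carpets.
Let $\nu\ge2$ and $l\ge3$ be integers, and let $K_1\subsetneq[0,1]^\nu$ be a union of $b$ closed cubes of the grid $l^{-1}\Z^\nu$.
We assume the four conditions of \cite[Section 2.2]{BBKT}: invariance under the isometries of the unit cube, connectedness, non-diagonality, and inclusion of the edges of the unit cube.
Iterating the pattern $K_1$ gives a \emph{generalized Sierpi\'nski carpet} $K$, which is the union of $b^k$ \emph{cells} of level $k$.
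Let $\mu$ be its uniform probability measure and $d$ its geodesic metric, which is comparable to the Euclidean one.
Brownian motion on $K$ corresponds to a strongly local, regular Dirichlet form with the following properties (\cite{BB,BBKT}; see \cite[Section 2]{Kaj} for this formulation).
\begin{enumerate}[(i)]
\item It is invariant under the isometries of the unit cube.
\item A function $f\in C(K)$ lies in $\F$ if and only if its restrictions $f_Q$ to the level one cells $Q$, rescaled to $K$, lie in $\F$. In that case $\E(f,f)=\kappa\sum_Q\E(f_Q,f_Q)$, where $\kappa>0$ is a constant.
\item \ref{sg} holds, where $l^\beta=L:=b\kappa$.
\end{enumerate}

\begin{theorem}\label{t-carpet}
For Brownian motion on any generalized Sierpi\'nski carpet, there is a continuous function $F$ on $K\times K\times\R$ such that
\begin{equation}\label{e-var}
-t^{1/(\beta-1)}\log p_t(x,y)=F\big(x,y,\log(1/t)\big)+o(1)\qquad\text{as }t\downarrow0,
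\end{equation}
uniformly in $x,y\in K$, and such that the following hold.
\begin{enumerate}[\upshape(a)]
\item If $\nu=2$, then $(al^n)_{n\ge1}$ is a scaling sequence for every $a>0$, and $F$ is periodic in its last variable with period $(\beta-1)\log l$.
\item On the standard carpet \textup($\nu=2$, $l=3$\textup), with the scaling sequence $(l^n)$, there are three functions $\alpha_0,\alpha_{1/2},\alpha_1$ with $\alpha_j(L\lambda)=l\alpha_j(\lambda)$ and the following property.
For every absolutely continuous $\gamma$ and almost every $s$ with $\gamma'(s)\ne0$, the vector $\gamma'(s)$ has slope $j\in\{0,\frac12,1\}$ up to a symmetry of the square, and $|\dot\gamma|_\lambda(s)=\alpha_j(\lambda)|\gamma'(s)|$.
\item For any $\nu$, the sequence $(al^{n_k})$ is a scaling sequence whenever $a>0$ and $n_k\to\infty$ is eventually constant modulo every integer. The function $F$ is almost periodic in its last variable.
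\end{enumerate}
\end{theorem}
In particular, the large deviation principle holds on every planar carpet along each sequence $\varepsilon_n=u\,l^{-n(\beta-1)}$, $u>0$.

The last variable in \eqref{e-var} cannot be dropped in general.
The \emph{frame carpet} of side $l$ is the planar carpet that retains the $4l-4$ squares along the boundary. For $l=3$ it is the standard carpet.

\begin{theorem}\label{t-osc}
On the frame carpet of side $l$, with $l$ sufficiently large, the limit $\lim_{t\downarrow0}t^{1/(\beta-1)}\log p_t(x,y)$ does not exist for any $x\ne y$.
\end{theorem}

\begin{remark}
Several ingredients are borrowed. Deriving exponential decay from a form inequality goes back to Agmon \cite{Agm}.
The nearly optimal weights in Proposition \ref{p-dual} come from the supersolution construction of Hardy weights of Devyver, Fraas and Pinchover \cite{DFP}.
For periodic and random potentials in $\R^n$, the decay of the resolvent has variational formulas \cite{Sch,Rue}, and its Legendre transform gives a rate function \cite{Szn}.
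Our lower bound on $p_t$ uses the one-dimensional case of the Shapley--Folkman convexification argument.
The folding of Brownian motion on carpets is from \cite{BBKT}, and the list of slopes in Theorem \ref{t-carpet}(b) is known \cite{DT}.
\end{remark}

\section{Off-diagonal estimates with matching exponents}
In this section $c,C$ denote positive constants that depend only on the constants in \ref{vd} and \ref{sg}. Put
\begin{align*}
h_t(x,y)&=C_0-\log\Big(p_t(x,y)\sqrt{V(x,t^{1/\beta})V(y,t^{1/\beta})}\Big),\\
g_\lambda(x,y)&=\inf_{t>0}\big(h_t(x,y)+\lambda t\big).
\end{align*}
By \ref{sg} we may fix $C_0$ so that $h_t\ge1$ and
\begin{equation}\label{e-hg}
h_t(x,y)\asymp1+\Phi(t,d(x,y)),\qquad g_\lambda(x,y)\asymp1+\lambda^{1/\beta}d(x,y).
\end{equation}

\subsection{Gluing and splitting}
The function $h$ behaves like a minimal cost, up to logarithmic errors.

\begin{lemma}\label{l-chain}
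\begin{enumerate}[\upshape(a)]
\item If $0<\tau\le t$ and $d(y,y')\le\tau^{1/\beta}$, then $p_{t+\tau}(x,y')\ge c\,p_t(x,y)$.
\item If $s\le t$, then $h_t\le h_s+C$.
\item If $\tau,s_1,\dots,s_n>0$ and $t\ge\sum_is_i+3n\tau$, then
\[
h_t(x_0,x_n)\le\sum_{i=1}^nh_{s_i}(x_{i-1},x_i)+Cn\log(t/\tau).
\]
\item For all $t,x,y$ there exists $z$ such that
\[
h_{t/2}(x,z)+h_{t/2}(z,y)\le h_t(x,y)+C\log(1+h_t(x,y)).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $a\ge3$ and $s=\tau/(a-1)$. For every $w\in M$,
\[
\Phi(as,d(w,y'))\le2a^{-1/(\beta-1)}\Phi(s,d(w,y))+2 .
\]
If $a$ is a large constant, \ref{sg} and \ref{vd} therefore give $p_{as}(w,y')\ge c\,p_s(w,y)$. Integrate this against $p_{t-s}(x,w)\,d\mu(w)$.

(b) For a large constant $a$, the case $t\ge as$ follows from \eqref{e-hg}. The case $t\le as$ follows from boundedly many applications of (a) with $y'=y$.

(c) Let $r=\tau^{1/\beta}$. Using (a) twice, then (b) and \ref{vd}, we get for all $s>0$
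\begin{equation}\label{e-ball}
p_{s+3\tau}(w,w')\ge\frac{c\,(1+s/\tau)^{-C}e^{-h_s(x,y)}}{\sqrt{V(x,r)V(y,r)}},\qquad w\in B(x,r),\ w'\in B(y,r).
\end{equation}
By (b) we may assume that $t=\sum_i(s_i+3\tau)$. Restrict the $i$-th variable in the Chapman--Kolmogorov equation to $B(x_i,r)$ and apply \eqref{e-ball} to each factor.

(d) Let $S\ge2$ be the infimum over $z$ of the left side. Taking a midpoint shows that $S\le Ch_t(x,y)$.
If $u\ge S$, then $e^{-u}\le e^{1-S}e^{-u/S}$. The Chapman--Kolmogorov equation thus gives
\[
e^{-h_t(x,y)}\le Ce^{-S}\int_M\frac{e^{-h_{t/2}(x,z)/S}}{V(z,t^{1/\beta})}\,d\mu(z)\le Ce^{-S}S^C .
\]
The last step is a summation over dyadic annuli, using \eqref{e-hg} and \ref{vd}.
\end{proof}

\subsection{Optimal perturbations}
For fixed $\lambda$, Davies' method with the class \eqref{e-adm} loses at most a logarithm.

\begin{prop}\label{p-dual}
For all $\lambda>0$ we have $|\rho_\lambda-g_\lambda|\le C\log(1+g_\lambda)$ on $M\times M$. In particular,
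\begin{equation}\label{e-rho}
c\lambda^{1/\beta}d(x,y)-C\le\rho_\lambda(x,y)\le C\lambda^{1/\beta}d(x,y)+C .
\end{equation}
\end{prop}
\begin{proof}
Let $\tau=1/\lambda$, $B=B(x,\tau^{1/\beta})$, $B'=B(y,\tau^{1/\beta})$ and $g=g_\lambda(x,y)$.

Let $\psi$ be $\lambda$-admissible, and put $f_t=e^\psi P_t(e^{-\psi}\mathbf 1_{B'})\in\F_b$. By the Leibniz and chain rules,
\begin{align*}
\frac d{dt}\norm{f_t}_2^2&=-2\E(e^{-\psi}f_t,e^\psi f_t)\\
&=-2\E(f_t,f_t)+2\int f_t^2\,d\Gamma(\psi,\psi)\le2\lambda\norm{f_t}_2^2 .
\end{align*}
Hence $\int_Bf_{s+3\tau}\,d\mu\le e^{\lambda s+3}\sqrt{\mu(B)\mu(B')}$. By \eqref{e-ball} and Jensen's inequality, the same integral is at least
\[
c\,(1+\lambda s)^{-C}e^{-h_s(x,y)}e^{\psi_B-\psi_{B'}}\sqrt{\mu(B)\mu(B')} .
\]
Choosing $s$ with $h_s(x,y)+\lambda s\le g+1$, we obtain $\rho_\lambda(x,y)\le g+C\log(1+g)$.

For the converse, define
\[
u=\lambda\mu(B)\int_\tau^\infty e^{-\lambda s}p_s(x,\cdot)\,ds,\qquad
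u'=\lambda\mu(B')\int_\tau^\infty e^{-\lambda s}p_s(y,\cdot)\,ds .
\]
Each is the image under the $\lambda$-resolvent of a nonnegative function in $L^2\cap L^\infty$.
So $u\in\F_b$ and $\E(u,w)+\lambda\int uw\,d\mu\ge0$ for $0\le w\in\F$, and likewise for $u'$.
Let $\eta>0$, $a=\log(1+u/\eta)$ and $a'=\log(1+u'/\eta)$. For $f\in\F_b$, the choice $w=f^2/(u+\eta)$ gives
\[
\int f^2\,d\Gamma(a,a)\le2\int f\,d\Gamma(f,a)+\lambda\norm f_2^2 .
\]
Average this with the same inequality for $a'$. With $\psi=(a-a')/2$ and $\zeta=(a+a')/2$, the result is
\[
\int f^2\,d\Gamma(\psi,\psi)\le2\int f\,d\Gamma(f,\zeta)-\int f^2\,d\Gamma(\zeta,\zeta)+\lambda\norm f_2^2 .
\]
By the Cauchy--Schwarz inequality, the right side is at most $\E(f,f)+\lambda\norm f_2^2$. Thus $\psi$ is $\lambda$-admissible.

By \ref{sg}, $u\ge c$ on $B$ and $u'\ge c$ on $B'$. Since $h_s(x,y)+\lambda s\ge\max(g,\lambda s)$, Lemma \ref{l-chain}(a) gives
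\[
\sqrt{\frac{\mu(B')}{\mu(B)}}\ \sup_{B'}u\le C\lambda\int_0^\infty e^{-\lambda s-h_s(x,y)}\,ds\le C(1+g)e^{-g},
\]
and symmetrically for $\sup_Bu'$. Letting $\eta\downarrow0$ in $\psi_B-\psi_{B'}$, we conclude that
\[
\rho_\lambda(x,y)\ge-\tfrac12\log\Big(\sup_{B'}u\cdot\sup_Bu'\Big)-C\ge g-\log(1+g)-C .
\]
Finally, \eqref{e-rho} follows from \eqref{e-hg}.
\end{proof}

\subsection{Proof of Theorem \ref{t-main}}\label{ss-main}
Write $d=d(x,y)$, $h=h_t(x,y)$ and $A=A^\delta_t(x,y)$.
By \ref{vd}, $h$ differs from $-\log(V(x,t^{1/\beta})p_t(x,y))$ by $O(\log N)$, so we must estimate $h-A$. We shall use the identity
\begin{equation}\label{e-scale}
\lambda^{1/\beta}d=(\lambda t)^{1/\beta}N^{1-1/\beta}.
\end{equation}
A chain with $\lceil m\rceil$ steps along a geodesic shows, by \eqref{e-rho}, that $0\le A\le CN$. Also $h\le C_1N$ for some constant $C_1$. We may therefore assume that $N$ is larger than any given constant.

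\smallskip\noindent\emph{Upper bound on the heat kernel.}
We construct a chain whose steps carry durations. The cost of a step $(z,z')$ of duration $s$ is $h_s(z,z')$, and the step is \emph{long} if $d(z,z')>\delta$.
Stage $0$ consists of the single step $(x,y)$ with duration $t$.
To pass from stage $j$ to stage $j+1$, split every long step in two by Lemma \ref{l-chain}(d).
Let $S_j$ be the total cost and $n_j$ the number of long steps at stage $j$.

A long step at stage $i$ has duration $2^{-i}t$, so it costs at least
\[
c\,\Phi(2^{-i}t,\delta)=c\,(N/m)(2^i/m)^{1/(\beta-1)} .
\]
Suppose that $S_i\le(C_1+1)N$ for all $i\le j$. Then
\begin{equation}\label{e-count}
n_i\le\min\big\{2^i,\ Cm(m2^{-i})^{1/(\beta-1)}\big\}\qquad\text{for }i\le j .
\end{equation}
Hence $\sum_{i\le j}n_i\le Cm$, with $C$ independent of $j$. Each split adds at most $C\log N$ to the cost, so
\[
S_{j+1}\le h+Cm\log N\le(C_1+1)N,
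\]
because $m\le\sqrt N$ and $N$ is large.
By induction \eqref{e-count} holds for all $j$, and the procedure stops.
It produces a $\delta$-chain with $n\le Cm$ steps, total duration $t$ and total cost at most $h+Cm\log N$. Consequently
\[
\sum_ig_\lambda(x_{i-1},x_i)-\lambda t\le h+Cm\log N\qquad\text{for all }\lambda>0 .
\]
If $C_2$ is large and $\lambda t\ge C_2N$, then $\sum_i\rho_\lambda(x_{i-1},x_i)-\lambda t\le Cm$ by \eqref{e-rho} and \eqref{e-scale}.
If $\lambda t\le C_2N$, Proposition \ref{p-dual} allows us to replace $g_\lambda$ by $\rho_\lambda$ at a price of $C\log N$ per step. Therefore
\begin{equation}\label{e-upper}
A\le\sup_{\lambda>0}\Big(\sum_i\rho_\lambda(x_{i-1},x_i)-\lambda t\Big)\le h+Cm\log N .
\end{equation}

\smallskip\noindent\emph{Lower bound on the heat kernel.}
Take a $\delta$-chain such that
\begin{equation}\label{e-near}
\sum_{i=1}^n\rho_\lambda(x_{i-1},x_i)-\lambda t\le A+1\qquad\text{for all }\lambda>0 .
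\end{equation}
By the triangle inequality, deleting points preserves \eqref{e-near}.
From each retained point, move to the first later point at distance at least $\delta$, or to the final point if there is none.
We may thus assume that all steps have length at most $2\delta$, and that all but the last have length at least $\delta$.
For $\lambda=N/t$ we have $\lambda^{1/\beta}\delta=N/m\ge\sqrt N$.
So \eqref{e-rho} and \eqref{e-near} give $c(n-1)N/m\le CN$, that is, $n\le Cm$.

We now distribute the time among the steps. Let $\tau=t/N$ and $t'=t-3n\tau\ge t/2$. For each $\lambda$ choose $s_i(\lambda)>0$ with
\[
h_{s_i(\lambda)}(x_{i-1},x_i)+\lambda s_i(\lambda)\le g_\lambda(x_{i-1},x_i)+1 .
\]
By \eqref{e-hg},
\begin{equation}\label{e-si}
\lambda s_i(\lambda)\le C(1+\lambda^{1/\beta}\delta).
\end{equation}
In view of \eqref{e-scale}, the inequality $\sum_is_i(\lambda)>t'$ forces $\lambda t\le CN$.
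Let $j$ be the least positive integer with $\sum_is_i(j/t)\le t'$, and put $\lambda=j/t$ and $\lambda'=(j-1)/t$. Then $\lambda t\le CN$.

If $j=1$, let $s_i=s_i(\lambda)$. If $j>1$, start from the numbers $s_i(\lambda)$ and replace them one at a time by $s_i(\lambda')$. Stop just before the sum first exceeds $t'$, and call the resulting numbers $s_i$.
In both cases, by \eqref{e-si} and $g_{\lambda'}\le g_\lambda$,
\begin{gather*}
\sum_is_i\le t',\qquad\lambda'\Big(t'-\sum_is_i\Big)\le\frac{CN}m,\\
h_{s_i}(x_{i-1},x_i)+\lambda's_i\le g_\lambda(x_{i-1},x_i)+1 .
\end{gather*}
Moreover $\lambda't'\ge\lambda t-Cm$. Lemma \ref{l-chain}(c) now gives
\begin{align*}
h&\le\sum_ih_{s_i}(x_{i-1},x_i)+Cm\log N\\
&\le\sum_ig_\lambda(x_{i-1},x_i)-\lambda t+C\Big(\frac Nm+m\log N\Big).
\end{align*}
Since $\lambda t\le CN$, Proposition \ref{p-dual} and \eqref{e-near} yield $h\le A+C(N/m+m\log N)$. \qed

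\subsection{Proof of Theorem \ref{t-ldp}}
Put
\[
\rho^N_\lambda=N^{-1}\rho_{\lambda N^\beta},\qquad g^N_\lambda=N^{-1}g_{\lambda N^\beta},\qquad h^N_t=N^{-1}h_{tN^{1-\beta}},
\]
so that $g^N_\lambda=\inf_t(h^N_t+\lambda t)$. By \eqref{e-rho},
\begin{equation}\label{e-rhoN}
c\lambda^{1/\beta}d-C/N\le\rho^N_\lambda\le C\lambda^{1/\beta}d+C/N .
\end{equation}
Consider sets of the form $(0,\Lambda]\times B\times B$, where $B$ is a closed ball and hence compact.
On such a set $\rho^N-g^N\to0$ uniformly, by Proposition \ref{p-dual}. Also $g_\lambda\le g_{\lambda'}\le(\lambda'/\lambda)g_\lambda$ for $\lambda\le\lambda'$.
Together with \eqref{e-rhoN} and the triangle inequality, this shows that $\rho^N$ is asymptotically equicontinuous in $(\lambda,x,y)$.
The Arzel\`a--Ascoli argument therefore produces scaling subsequences, and shows that along any scaling sequence the convergence is uniform on these sets.
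By \eqref{e-rhoN}, $D_\lambda$ is a metric comparable to $\lambda^{1/\beta}d$.

(a) The volume factors contribute $O(\log N_k)$ to $\log p_{\varepsilon_kt}$, locally uniformly.
It is thus enough to prove that $a_k:=h^{N_k}_{t_k}(x_k,y_k)\to J_t(x,y)$ whenever $(t_k,x_k,y_k)\to(t,x,y)$.
If $x=y$, this follows from \eqref{e-hg}, since $J_t(x,x)=0$. Let $r=d(x,y)>0$.

Given a rectifiable curve $\gamma$ from $x$ to $y$ and $m\ge1$, choose an $r/(2m)$-chain along $\gamma$ and replace its endpoints by $x_k,y_k$.
For this chain, \eqref{e-rhoN} confines the supremum over the rescaled $\lambda$ to a bounded range. Theorem \ref{t-main} gives
\[
\limsup_ka_k\le\sup_\lambda\big(\ell_\lambda(\gamma)-\lambda t\big)+C\Phi(t,r)/m .
\]
Hence $\limsup_ka_k\le J_t(x,y)$.

Conversely, let $a=\liminf_ka_k$ and fix $m$. The chains in \eqref{e-upper} have at most $Cm$ steps.
A subsequential limit of them is an $r/m$-chain $(z_i)$ from $x$ to $y$, with at most $Cm$ steps, such that $\sum_iD_\lambda(z_{i-1},z_i)\le a+\lambda t$ for all $\lambda$.
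Join its points by $d$-geodesics to get a curve $\gamma_m$ of length at most $Cr$, parametrized on $[0,1]$ at constant speed.
A subsequence of $(\gamma_m)$ converges uniformly to a rectifiable curve $\gamma$.
Any finite sequence of points along $\gamma$ is a limit of points of these chains, taken in order.
So $\ell_\lambda(\gamma)\le a+\lambda t$ for all $\lambda$ by the triangle inequality, and $J_t(x,y)\le a$.

(b) For $x\ne y$, \eqref{e-hg} confines the infimum in $g^N_\lambda(x,y)=\inf_t(h^N_t(x,y)+\lambda t)$ to a compact subset of $(0,\infty)$.
By (a), $D_\lambda=\inf_t(J_t+\lambda t)\ge\inf_\gamma\ell_\lambda(\gamma)$. Thus $D_\lambda$ is a proper length metric, and so it is geodesic.

(c) By \eqref{e-exit} and the Markov property, for $0<\eta\le1$,
\[
\PP_x\Big(\sup_{s,s'\in[0,1],\,|s-s'|\le\eta}d(X_{\varepsilon_ks},X_{\varepsilon_ks'})>3r\Big)\le C\eta^{-1}e^{-cN_k\Phi(\eta,r)} .
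\]
Summing over $\eta=2^{-j}$, with $r=R\eta^{1/(2\beta)}$ and $R$ large, proves exponential tightness.
By (a), the density of $(X_{\varepsilon_kt_i})_{1\le i\le n}$ is $\exp(-N_k(\sum_iJ_{t_i-t_{i-1}}(x_{i-1},x_i)+o(1)))$, locally uniformly, where $t_0=0$ and $x_0=x$.
Since $\mu$ is finite on compact sets and positive on open sets, the finite dimensional large deviation principles follow.
The Dawson--G\"artner theorem and the inverse contraction principle \cite[Theorems 4.6.1 and 4.2.4]{DZ} give the large deviation principle on path space. On paths starting at $x$, its good rate function is
\[
\tilde I(\gamma)=\sup_{0=t_0<\dots<t_n=1}\ \sum_iJ_{t_i-t_{i-1}}\big(\gamma(t_{i-1}),\gamma(t_i)\big).
\]

The definition of $J$ shows that $\tilde I\le I$. For the converse, note that $J_t\ge\sup_\lambda(D_\lambda-\lambda t)\ge c\,\Phi(t,d)$.
If $\tilde I(\gamma)<\infty$, then $\gamma$ is therefore absolutely continuous, by H\"older's inequality. For almost every $s$,
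\begin{equation}\label{e-md}
D_\lambda(\gamma(s+u),\gamma(s+u'))=|\dot\gamma|_\lambda(s)\,|u-u'|+o(|u|+|u'|).
\end{equation}
Indeed, $|\dot\gamma|_\lambda=\sup_j|\frac d{ds}D_\lambda(\gamma(s),z_j)|$ almost everywhere, for a dense sequence $(z_j)$ \cite[proof of Theorem 1.1.2]{AGS}. This gives the lower bound in \eqref{e-md}, and the upper bound holds at Lebesgue points of $|\dot\gamma|_\lambda$.
Now write the sum over the $n$-th dyadic partition as the integral of a step function.
By \eqref{e-md}, the lower limit of these step functions is almost everywhere at least $|\dot\gamma|_\lambda-\lambda$ for all rational $\lambda$.
The same then holds for all $\lambda$, since $D_\lambda$ is increasing in $\lambda$. Fatou's lemma gives $\tilde I\ge I$. \qed

\section{Scaling limits on Sierpi\'nski carpets}
Fix a generalized Sierpi\'nski carpet $K$ and $\lambda>0$, and put
\[
d_n=l^{-n}\rho_{\lambda L^n}.
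\]
Constants may now depend on $K$ and $\lambda$. The pseudometrics $d_n$ are invariant under the isometries of the cube, and
\begin{equation}\label{e-dn}
c|x-y|-Cl^{-n}\le d_n(x,y)\le C|x-y|+Cl^{-n}.
\end{equation}
By Theorem \ref{t-ldp} and its proof, every subsequence has a further subsequence converging uniformly to a geodesic metric.
To identify two such limits, we show that they assign the same speed to every curve.
After magnification a curve looks like a line, and a cheap way to follow a line at one scale can be copied to finer scales.

\subsection{Folding}
Define $\varpi:\R^\nu\to[0,1]^\nu$ by $\varpi(z)_i=\operatorname{dist}(z_i,2\Z)$.
Let $\varphi(z)=\varpi(lz)$, so that $\varphi^k(\varpi(z))=\varpi(l^kz)$.
For a cell $Q$ of level $k$, the map $\varphi^k$ sends the cube of $Q$ bijectively onto $[0,1]^\nu$.
Let $\theta_Q$ be the similarity of $\R^\nu$ that extends its inverse. By symmetry, $\theta_Q(K)=Q$.

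\begin{lemma}\label{l-fold}
For all $n,k\ge0$ and $x,z\in K$,
\[
\Big|d_n(\varphi^kx,z)-l^k\min_Qd_{n+k}(x,\theta_Qz)\Big|\le C(n+1)l^{-n},
\]
where $Q$ ranges over the cells of level $k$.
\end{lemma}
\begin{proof}
Let $\Pi f=f\circ\varphi^k$. Its adjoint in $L^2$ is $\Pi^*f=b^{-k}\sum_Qf\circ\theta_Q$.
By properties (i) and (ii) and regularity, both operators are bounded on $\F$, and $\E(\Pi f,f')=L^k\E(f,\Pi^*f')$.
So $\Pi$ intertwines the generator with $L^k$ times the generator, and $P_t\Pi=\Pi P_{L^kt}$. In terms of kernels,
\[
p_s(\varphi^kx,z)=b^{-k}\sum_Qp_t(x,\theta_Qz),\qquad s=L^kt .
\]
Suppose that $s\le1$. Then $V(\cdot,s^{1/\beta})\asymp b^kV(\cdot,t^{1/\beta})$, so that $e^{-h_s(\varphi^kx,z)}\asymp\sum_Qe^{-h_t(x,\theta_Qz)}$.
A cell containing $x$ contributes at least $\exp(-Cs^{-1/(\beta-1)})$ to this sum.
The cells with $|x-\theta_Qz|\ge Rl^{-k}$ contribute at most $\sum_{j\ge R}Cj^\nu\exp(-cjs^{-1/(\beta-1)})$, which is smaller if $R$ is a large integer constant.
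The number of remaining cells is bounded. Hence
\[
\Big|h_s(\varphi^kx,z)-\min_Qh_t(x,\theta_Qz)\Big|\le C .
\]
This also holds for $s>1$, when both terms are bounded.
It follows that $g_{\lambda L^n}(\varphi^kx,z)$ and $\min_Qg_{\lambda L^{n+k}}(x,\theta_Qz)$ differ by at most $C$.
Both are $O(l^n)$, so Proposition \ref{p-dual} completes the proof.
\end{proof}

The next lemma says that all cells are almost isometric copies of $K$. The uniformity in $k$ is essential.

\begin{lemma}\label{l-cell}
There is a sequence $\omega_n\to0$ such that
\[
\big|l^kd_{n+k}(\theta_Qz,\theta_Qw)-d_n(z,w)\big|\le\omega_n
\]
for all $k\ge0$, all cells $Q$ of level $k$, and all $z,w\in K$.
\end{lemma}
\begin{proof}
Let $n_j\to\infty$, and let $Q_j$ be cells of arbitrary levels $k_j$.
The set $\theta_{Q_j}^{-1}(K)$ contains $K$ and is a union of integer translates of $K$. On this set define
\[
e_j(z,w)=l^{k_j}d_{n_j+k_j}(\theta_{Q_j}z,\theta_{Q_j}w).
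\]
It satisfies the bounds \eqref{e-dn} with $n=n_j$.
After passing to a subsequence, $K'=\theta_{Q_j}^{-1}(K)\cap[-1,2]^\nu$ does not depend on $j$, $e_j\to e$ uniformly on $K'\times K'$, and $d_{n_j}\to D$ uniformly with $D$ geodesic.
It suffices to prove that $e=D$ on $K\times K$.

Lemma \ref{l-fold} gives $e\ge D$. It also shows that, if $z,w\in K$ are close, there is $w'\in K'$ with
\[
\varpi(w')=w,\qquad e(z,w')=D(z,w),\qquad|z-w'|\le C|z-w| .
\]
Let $\gamma$ be a $D$-geodesic of unit speed. For almost every $s$, the derivative $\gamma'(s)$ exists, and $\gamma_i'(s)=0$ for each $i$ with $\gamma_i(s)\in\{0,1\}$.
Take $z=\gamma(s)$ and $w=\gamma(s+u)$, with $u>0$ small.
If $0<z_i<1$, then $w_i'=w_i$. Otherwise $|w_i'-z_i|=|w_i-z_i|=o(u)$.
So $|w'-w|=o(u)$, and $e(z,w)\le u+o(u)$.
The Lipschitz function $s\mapsto e(\gamma(0),\gamma(s))$ thus has derivative at most $1$ almost everywhere, which proves $e\le D$.
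\end{proof}

\subsection{Speeds along lines}
Let $\tilde K=\varpi^{-1}(K)$ and $\tilde K_1=\varpi^{-1}(K_1)$. By symmetry, $\tilde K=K+\Z^\nu$, $\tilde K_1=K_1+\Z^\nu$, and
\begin{equation}\label{e-digits}
z\in\tilde K\iff l^iz\in\tilde K_1\text{ for all }i\ge0 .
\end{equation}
Fix $v\in\R^\nu\setminus\{0\}$, and let $H$ be the smallest subspace that contains $v$ and is spanned by rational vectors.
By Kronecker's theorem, the closure of $\R v+\Z^\nu$ is $H+\Z^\nu$. Put
\[
Y=\{z:z+\R v\subset\tilde K\}=\{z:z+H\subset\tilde K\}.
\]
A \emph{piece} is a segment $\sigma=z+[0,T]v\subset\tilde K$, with $T>0$, that lies in one closed cube of the grid $\Z^\nu$.
We write $|\sigma|=T$ and $d_n(\sigma)=d_n(\varpi(z),\varpi(z+Tv))$.
By symmetry, $d_n(\sigma)$ is invariant under integer translations of $\sigma$.

Every closed grid cube that contains the midpoint of a piece contains the whole piece, because it meets any other grid cube in a face.
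Hence, if the midpoint of $\varpi(l^{-k}\sigma)$ lies in the cube of a level $k$ cell $Q$, then $\varpi(l^{-k}\sigma)=\theta_Q(\varpi(\sigma))\subset Q$.
In that case Lemma \ref{l-cell} gives
\begin{equation}\label{e-piece}
\big|l^kd_{n+k}(l^{-k}\sigma)-d_n(\sigma)\big|\le\omega_n .
\end{equation}
We say that $z\in Y$ \emph{has speed $a$ along} a sequence $m_p\to\infty$ if $d_{m_p}(\sigma)-a|\sigma|\to0$, uniformly over the pieces $\sigma\subset z+H$.

\begin{lemma}\label{l-blow}
Suppose that $d_{n_j}\to D$ uniformly. Let $\gamma$ be a curve in $K$ with $\gamma'(s)=v$, for which \eqref{e-md} holds at $s$ for the metric $D$, with metric speed $a$.
Suppose that $l^{i_p}\gamma(s)\to z$ modulo $\Z^\nu$, where $i_p\to\infty$.
Then $z\in Y$, and $z$ has speed $a$ along $m_p=n_{j_p}-i_p$ whenever $j_p\to\infty$ sufficiently fast.
\end{lemma}
\begin{proof}
Take $j_p$ so large that $m_p\to\infty$ and $l^{i_p}\|d_{n_{j_p}}-D\|_\infty\to0$. There are $\mathbf k_p\in\Z^\nu$ such that, for every $u\in\R$,
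\begin{equation}\label{e-blow}
l^{i_p}\gamma(s+l^{-i_p}u)=z+uv+\mathbf k_p+o(1).
\end{equation}
The left side belongs to the closed periodic set $\tilde K$, so $z\in Y$.

Let $\sigma\subset z+\R v$ be a piece. Its midpoint is at positive distance from the union of the closed grid cubes that do not contain it.
By \eqref{e-blow}, for large $p$ the midpoint of $l^{-i_p}(\sigma+\mathbf k_p)$ therefore lies in the cube of a cell of level $i_p$.
Now \eqref{e-piece}, \eqref{e-blow} and \eqref{e-md} give
\[
d_{m_p}(\sigma)=l^{i_p}D\big(l^{-i_p}(\sigma+\mathbf k_p)\big)+o(1)=a|\sigma|+o(1).
\]
Thus every subsequential limit $D^*$ of $(d_{m_p})$ satisfies $D^*(\sigma)=a|\sigma|$ for the pieces in $z+\R v+\Z^\nu$.
If $v_i=0$, then the $i$-th coordinate vanishes on $H$.
So any piece in $z+H$, shortened slightly at both ends, remains a piece under small translations in $H$.
By density and continuity, $D^*(\sigma)=a|\sigma|$ for all pieces in $z+H$. Since $D^*$ was an arbitrary subsequential limit, the lemma follows.
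\end{proof}

\begin{lemma}\label{l-copy}
Let $z$ have speed $a$ along $(m_p)$, and let $z'$ have speed $a'$ along $(m'_p)$.
Suppose that for every $\eta>0$ there are $p,p'>1/\eta$ and $w\in Y$ such that
\[
k:=m'_{p'}-m_p\ge0,\qquad|w-z'|<\eta,\qquad l^kw\in z+H+\Z^\nu .
\]
Then $a'\le a$.
\end{lemma}
\begin{proof}
Fix a piece $\sigma'\subset z'+H$ on which the $i$-th coordinate takes no integer value whenever $v_i\ne0$.
For small $\eta$, the segment $\sigma=\sigma'+w-z'$ is also a piece.
By \eqref{e-dn}, $a'|\sigma'|\le d_{m_p+k}(\sigma)+o(1)$ as $\eta\to0$.
Cut $l^k\sigma\subset z+H+\Z^\nu$ into at most $Cl^k$ pieces $\sigma_i$.
Since $\varpi(l^{-k}\sigma_i)\subset K$, the estimate \eqref{e-piece} applies to each of them. By the triangle inequality,
\[
d_{m_p+k}(\sigma)\le l^{-k}\sum_i\big(d_{m_p}(\sigma_i)+\omega_{m_p}\big)\le a|\sigma'|+o(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t-carpet}}\label{ss-carpet}
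Since $\rho^{aN}_\lambda=a^{-1}\rho^N_{a^\beta\lambda}$, a constant multiple of a scaling sequence is a scaling sequence. So it is enough to study the sequence $(d_n)$.

Suppose that $d_{n_j}\to D$ and $d_{n_j'}\to D'$, and let $\gamma$ be an absolutely continuous curve in $K$.
For almost every $s$, the derivative $v=\gamma'(s)$ exists and \eqref{e-md} holds for $D$ and $D'$, with speeds $a$ and $a'$.
Both metrics are geodesic, so $D=D'$ will follow once we show that $a=a'$ at all such points.
If $v=0$, both speeds vanish. Otherwise, let $\Omega$ be the set of limit points of $(l^i\gamma(s))_{i\ge0}$ modulo $\Z^\nu$.
Then $\Omega\neq\emptyset$ and $l\Omega\subset\Omega$.
By Lemma \ref{l-blow}, each $z\in\Omega$ lies in $Y$, has speed $a$ along some $m_p=n_{j_p}-i_p$, and has speed $a'$ along $m_p'=n'_{j_p}-i_p$.

(a) Let $\nu=2$. Since $Y\neq\emptyset$ and $\tilde K\ne\R^2$, the space $H$ is the kernel of a form $\chi(z)=q_1z_1+q_2z_2$ with coprime integers $q_1,q_2$. Let
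\[
U=\R\setminus\chi(\R^2\setminus\tilde K_1).
\]
This set is closed and $\Z$-periodic. By \eqref{e-digits}, $z\in Y$ if and only if $l^i\chi(z)\in U$ for all $i\ge0$.
The complement of $\tilde K_1$ is a union of relatively open faces of the grid $l^{-1}\Z^2$.
Hence each interval $(j/l,(j+1)/l)$, $0\le j<l$, is either contained in $U$ or disjoint from $U$.
Call the digit $j$ \emph{good} in the first case.
Let $Y_0=\{z\in Y:\chi(z)\in\Z\}$, and let $Y_1$ be the set of $z$ for which $\chi(z)$ has, modulo $1$, a base $l$ expansion in good digits. Then $Y_1\subset Y$.

If $z\in Y$ and no $l^i\chi(z)$ is an integer, then $z\in Y_1$. Therefore $\Omega$ meets $Y_0\cup Y_1$.
We claim that the hypothesis of Lemma \ref{l-copy} holds, for arbitrary sequences, whenever $z,z'$ both lie in $Y_0$ or both lie in $Y_1$.
In the first case take $w=z'$.
In the second case, take $k$ large, and let the expansion of $\chi(w)$ consist of the first $k$ digits of $\chi(z')$ followed by the digits of $\chi(z)$. Such a point $w\in Y_1$ can be chosen with $|w-z'|\le l^{-k}$.
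Applying the claim with $z=z'\in\Omega$, in both directions, gives $a=a'$.

So $(d_n)$ converges for every $\lambda$. By Theorem \ref{t-ldp}(a), \eqref{e-var} holds with $F(x,y,\log(1/t))=t^{1/(\beta-1)}J_t(x,y)$. Replacing $n$ by $n+1$ in the limit shows that $F$ is periodic.

(b) For the standard carpet, $\R\setminus U$ is the union of the integer translates of the open interval with center $(q_1+q_2)/2$ and length $q/3$, where $q=|q_1|+|q_2|$.
If $q\ge4$, then $Y=\emptyset$, which is impossible. This leaves the three slopes in the statement.
If $q=3$ there are no good digits, so $Y_1=\emptyset$. If $q=2$, then $0\notin U$, so $Y_0=\emptyset$. If $q=1$, the digit $0$ is good, so $Y_0\subset Y_1$.
In each case the claim in (a) applies to any two points of $Y_0\cup Y_1$, even if they come from different curves with the same velocity $v$.
The speed is therefore a function of $v$ alone. It is homogeneous, by reparametrization, and invariant under the symmetries of the square.
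The relation $\alpha_j(L\lambda)=l\alpha_j(\lambda)$ follows from $D_{L\lambda}=lD_\lambda$.

(c) We prove that $D=D'$ under the assumption
\begin{equation}\label{e-cong}
\text{for every $q\ge1$,}\qquad n_j\equiv n_j'\pmod q\quad\text{for all large }j .
\end{equation}
Let $\type(z)$ be the set of relatively open faces, of all dimensions, of the grid $\Z^\nu$ that meet $z+H$. We use three facts.
\begin{enumerate}[(1)]
\item There are finitely many types up to integer translations. Indeed, for $z\in[0,1)^\nu$ the type consists of faces within bounded distance of $H$, and it is invariant under $H\cap\Z^\nu$, which is cocompact in $H$.
\item The type of $lz$ determines the type of $z$, and determines whether $z+H\subset\tilde K_1$.
\item If $\type(w)=\type(z)$, then $\operatorname{dist}(w,z+H)\le\sqrt\nu$.
\end{enumerate}
By (1) and $l\Omega\subset\Omega$, there is $z\in\Omega$ such that, for arbitrarily large $q$, we have $\type(l^qz)=\type(z+\mathbf k)$ for some $\mathbf k\in\Z^\nu$.
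Fix such a $q$, and let $\Theta w=l^{-q}(w+\mathbf k)$.

Suppose that $w\in Y$ and $\type(w)=\type(z)$. Then $\type(l^q\Theta w)=\type(l^qz)$.
By (2), $l^i\Theta w$ and $l^iz$ have the same type for $0\le i\le q$, and $l^i\Theta w+H\subset\tilde K_1$ for $i<q$. The last inclusion also holds for $i\ge q$, because $w\in Y$.
So $\Theta w\in Y$ and $\type(\Theta w)=\type(z)$. By (3), $\operatorname{dist}(\Theta w,z+H)\le\sqrt\nu\,l^{-q}$.
Iterate $\Theta$ starting from $z$, and translate the result along $H$. For every positive multiple $k$ of $q$, this gives $w\in Y$ with
\[
|w-z|\le\sqrt\nu\,l^{-q},\qquad l^kw\in z+H+\Z^\nu .
\]
Infinitely many $m_p$ lie in one residue class modulo $q$, and $m_p'\equiv m_p$ for large $p$ by \eqref{e-cong}.
As $q$ can be arbitrarily large, Lemma \ref{l-copy} applies with $z'=z$. Hence $a'\le a$, and by symmetry $a=a'$.
This proves the assertion about scaling sequences.

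Finally, let $T=(\beta-1)\log l$, and let $f(u)\in C(K\times K)$ be the left side of \eqref{e-var} at $t=e^{-u}$.
By Theorem \ref{t-ldp}, the limit $F(u)=\lim_rf(u+r!\,T)$ exists locally uniformly. Moreover $f(\cdot+n_jT)-f(\cdot+n_j'T)\to0$ locally uniformly whenever $n_j,n_j'\to\infty$ satisfy \eqref{e-cong}.
Take any $n_j\to\infty$ and $n_j'=n_j+r_j!$, with $r_j$ growing fast. This shows that $f(u)-F(u)\to0$ as $u\to\infty$, which is \eqref{e-var}.
Next take arbitrary integers $i_j,k_j$, and $n_j=i_j+r_j!$, $n_j'=n_j+k_j\,j!$, with $r_j$ growing fast. This shows that
\[
\sup_{u\in\R,\,k\in\Z}\norm{F(u+k\,j!\,T)-F(u)}_\infty\longrightarrow0\qquad\text{as }j\to\infty .
\]
Hence $F$ is almost periodic. \qed

\subsection{Proof of Theorem \ref{t-osc}}
Let $K$ be the frame carpet of side $l\ge5$, with the scaling sequence $(l^n)$.
In the notation of Section \ref{ss-carpet}, the image of the central hole under $\chi$ has length $(|q_1|+|q_2|)(1-2/l)$.
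This exceeds $1$ unless $v$ is parallel to an axis, and in that case $Y_0\subset Y_1$. As in the proof of Theorem \ref{t-carpet}(b), it follows that
\[
D_\lambda=\alpha(\lambda)\,d,\qquad\text{where }\alpha(\lambda)=D_\lambda\big((0,0),(1,0)\big).
\]
Suppose that the limit in the theorem exists for one pair $x\ne y$. Then $J_t(x,y)$ is a multiple of $t^{-1/(\beta-1)}$, and by Theorem \ref{t-ldp}(b), $\alpha(\lambda)$ is a multiple of $\lambda^{1/\beta}$.
We rule this out by estimating $\alpha$ directly from Definition \ref{d-rho}.

Write $\E(f)=\E(f,f)$. For a cell $Q$, let $f_Q$ be the restriction of $f$ to $Q$, transported to $K$ by translation and dilation.
On planar carpets, $\beta$ exceeds the Hausdorff dimension \cite[Section 5]{BB}. Consequently $\F\subset C(K)$, and there is a least $R<\infty$ such that $(\osc f)^2\le R\,\E(f)$ for all $f\in\F$ (see \cite{Bar,GHL}).
Let $\xi$ minimize $\E$ among the functions equal to $0$ on the left side of $K$ and to $1$ on the right side.
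By uniqueness, $0\le\xi\le1$, and $\xi$ is symmetric about the horizontal midline.
A linear time change does not affect the theorem, so we normalize $\E(\xi)=1$.

\smallskip\noindent\emph{Step 1: a series law.}
Let $Q_1,\dots,Q_k$ be consecutive cells of the same level in a row, and let $f\in\F$. We claim that there are points $x,y$ on the two end sides with
\begin{equation}\label{e-series}
|f(x)-f(y)|^2\le k\sum_i\E(f_{Q_i}).
\end{equation}
The images of the end sides are intervals, and we may assume that they are disjoint.
After truncation and an affine change, $f$ equals $0$ on the left end and $1$ on the right end.
Let $\iota$ be the left-right reflection, and put
\[
G=\sum_{i\text{ odd}}f_{Q_i}-\sum_{i\text{ even}}f_{Q_i}\circ\iota .
\]
The values on the common sides cancel. So $G$ is constant on the left side and on the right side of $K$, and the two constants differ by $1$.
Thus $1\le\E(G)\le k\sum_i\E(f_{Q_i})$, which proves the claim. The same holds for columns.

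\smallskip\noindent\emph{Step 2: bounds on $\kappa$ and $R$.}
Applying \eqref{e-series} to $\xi$ on the top and bottom rows of level one gives $1\ge2\kappa/l$.
Next consider the function equal to $0$ on the left column, to $1$ on the right column, and to $(j-1+\xi)/(l-2)$ on the $j$-th remaining cell of the top row and of the bottom row. Its energy is $2\kappa/(l-2)$, which must be at least $1$. Hence
\begin{equation}\label{e-kappa}
\frac{l-2}2\le\kappa\le\frac l2,\qquad\text{so that}\qquad\frac L{l^2}\to2\quad\text{and}\quad\beta\to2\quad\text{as }l\to\infty .
\end{equation}
If $\E(f)=1$, then $f$ oscillates by at most $\sqrt{R/\kappa}$ on each level one cell.
By \eqref{e-series}, it oscillates by at most $2\sqrt{R/\kappa}+\sqrt{l/\kappa}$ on each of the four sides of the frame.
So $\sqrt R\le6\sqrt{R/\kappa}+3\sqrt{l/\kappa}$. By \eqref{e-kappa}, this gives $R\le108$ for large $l$.

\smallskip\noindent\emph{Step 3: bounds on $\alpha$.} We claim that
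\begin{equation}\label{e-alpha}
\frac\lambda{1+R\lambda}\le\alpha(\lambda)^2\le\lambda+\frac{2(1+\lambda)}l .
\end{equation}
Let $a^2=\lambda/(1+R\lambda)$. Since $\norm f_\infty\le\norm f_2+\sqrt{R\,\E(f)}$, the Cauchy--Schwarz inequality gives $a^2\norm f_\infty^2\le\E(f)+\lambda\norm f_2^2$.
Define $\psi$ by $\psi_Q=a(j+\xi)$ on the level $n$ cells $Q$ in column $j$, for $0\le j<l^n$. This function is continuous, so it belongs to $\F$.
Applying property (ii) to the identity $\int f^2\,d\Gamma(\psi,\psi)=\E(\psi,\psi f^2)-\frac12\E(\psi^2,f^2)$, we obtain
\begin{align*}
\int f^2\,d\Gamma(\psi,\psi)&=\kappa^n\sum_Q\int f_Q^2\,d\Gamma(\psi_Q,\psi_Q)\\
&\le\kappa^n\sum_Qa^2\norm{f_Q}_\infty^2\le\E(f)+\lambda L^n\norm f_2^2 .
\end{align*}
So $\psi$ is $\lambda L^n$-admissible. Since $|\psi(x)-al^nx_1|\le a$, the lower bound in \eqref{e-alpha} follows.

Conversely, let $\psi$ be any $\lambda L^n$-admissible function.
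At level $n$, the bottom row has $l^n$ cells and the second row has $2l^{n-1}$ cells.
Let $f=1$ on the bottom row, $f_Q(x_1,x_2)=1-\xi(x_2,x_1)$ on the second row, and $f=0$ elsewhere.
Testing admissibility with $f$ and dividing by $\kappa^n$ gives
\begin{equation}\label{e-row}
\sum_{Q\text{ in the bottom row}}\E(\psi_Q)\le l^n\Big(\lambda+\frac{2(1+\lambda)}l\Big).
\end{equation}
By \eqref{e-series}, there are points $x,y$ on the ends of this row with
\[
|\psi(x)-\psi(y)|\le l^n\big(\lambda+2(1+\lambda)/l\big)^{1/2}.
\]
For some $k$ independent of $n$, these points and the balls of radius $(\lambda L^n)^{-1/\beta}$ about the two bottom corners lie in the corresponding corner cells of level $n-k$.
Apply \eqref{e-row} with $(n-k,\lambda L^k)$ in place of $(n,\lambda)$. It shows that $\psi$ oscillates by $O(l^{n/2})$ on each of these two cells.
Letting $n\to\infty$ proves the upper bound in \eqref{e-alpha}.

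\smallskip\noindent\emph{Step 4: conclusion.}
Let $\lambda_0=l^{-1/4}$ and $\lambda_1=l^{-1/2}$. By \eqref{e-alpha} and Step 2,
\[
\frac{\alpha(\lambda_0)^2/\lambda_0}{\alpha(\lambda_1)^2/\lambda_1}\longrightarrow1\qquad\text{as }l\to\infty .
\]
If $\alpha$ were a multiple of $\lambda^{1/\beta}$, this ratio would equal $(l^2/L)^{1/(4\beta)}$, which tends to $2^{-1/8}$ by \eqref{e-kappa}. This is impossible for large $l$. \qed

\begin{remark}
Two questions are not settled here.
The proof of Theorem \ref{t-osc} needs $l$ to be large, and we do not know whether $F$ depends on its last variable on the standard carpet.
By Theorem \ref{t-carpet}(b), this is now a question about the three log-periodic functions $\lambda^{-1/\beta}\alpha_j(\lambda)$.
We also do not know whether $F$ must be periodic when $\nu\ge3$.
Our argument gives only almost periodicity there, because the return times $q$ of a type may have a common divisor that depends on the direction $v$.
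\end{remark}

\begin{thebibliography}{BBKT}
\bibitem[Agm]{Agm} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.
\bibitem[AGS]{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem[AB]{AB} S. Andres, M. T. Barlow, Energy inequalities for cutoff functions and some applications, \emph{J. Reine Angew. Math.} 699 (2015).
\bibitem[ACK]{ACK} S. Andres, D. Croydon, T. Kumagai, Heat kernel fluctuations for stochastic processes on fractals and random media, arXiv:2310.11107.
\bibitem[Bar]{Bar} M. T. Barlow, \emph{Diffusions on fractals}, Lecture Notes in Math. 1690, Springer, 1998.
\bibitem[BB]{BB} M. T. Barlow, R. F. Bass, Brownian motion and harmonic analysis on Sierpinski carpets, \emph{Canad. J. Math.} 51 (1999).
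\bibitem[BBK]{BBK} M. T. Barlow, R. F. Bass, T. Kumagai, Stability of parabolic Harnack inequalities on metric measure spaces, \emph{J. Math. Soc. Japan} 58 (2006).
\bibitem[BBKT]{BBKT} M. T. Barlow, R. F. Bass, T. Kumagai, A. Teplyaev, Uniqueness of Brownian motion on Sierpi\'nski carpets, \emph{J. Eur. Math. Soc.} 12 (2010).
\bibitem[BK]{BK} G. Ben Arous, T. Kumagai, Large deviations of Brownian motion on the Sierpinski gasket, \emph{Stochastic Process. Appl.} 85 (2000).
\bibitem[CKS]{CKS} E. A. Carlen, S. Kusuoka, D. W. Stroock, Upper bounds for symmetric Markov transition functions, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23 (1987).
\bibitem[Dav]{Dav} E. B. Davies, Explicit constants for Gaussian upper bounds on heat kernels, \emph{Amer. J. Math.} 109 (1987).
\bibitem[DZ]{DZ} A. Dembo, O. Zeitouni, \emph{Large deviations techniques and applications}, 2nd ed., Springer, 1998.
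\bibitem[DFP]{DFP} B. Devyver, M. Fraas, Y. Pinchover, Optimal Hardy weight for second-order elliptic operator: an answer to a problem of Agmon, \emph{J. Funct. Anal.} 266 (2014).
\bibitem[DT]{DT} E. Durand-Cartagena, J. T. Tyson, Rectifiable curves in Sierpi\'nski carpets, \emph{Indiana Univ. Math. J.} 60 (2011).
\bibitem[EB]{EB} S. Eriksson-Bique, On the resistance conjecture, arXiv:2602.05477.
\bibitem[FOT]{FOT} M. Fukushima, Y. Oshima, M. Takeda, \emph{Dirichlet forms and symmetric Markov processes}, 2nd ed., de Gruyter, 2011.
\bibitem[GHL]{GHL} A. Grigor'yan, J. Hu, K.-S. Lau, Heat kernels on metric measure spaces and an application to semilinear elliptic equations, \emph{Trans. Amer. Math. Soc.} 355 (2003).
\bibitem[GT]{GT} A. Grigor'yan, A. Telcs, Two-sided estimates of heat kernels on metric measure spaces, \emph{Ann. Probab.} 40 (2012).
\bibitem[HR]{HR} M. Hino, J. A. Ram\'irez, Small-time Gaussian behavior of symmetric diffusion semigroups, \emph{Ann. Probab.} 31 (2003).
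\bibitem[HL]{HL} J. Hu, X. Li, The Davies method revisited for heat kernel upper bounds of regular Dirichlet forms on metric measure spaces, \emph{Forum Math.} 30 (2018).
\bibitem[Kaj]{Kaj} N. Kajino, An elementary proof that walk dimension is greater than two for Brownian motion on Sierpi\'nski carpets, \emph{Bull. Lond. Math. Soc.} 55 (2023); arXiv:2005.02524.
\bibitem[KM]{KM} N. Kajino, M. Murugan, On singularity of energy measures for symmetric diffusions with full off-diagonal heat kernel estimates, \emph{Ann. Probab.} 48 (2020).
\bibitem[Kum]{Kum} T. Kumagai, Short time asymptotic behaviour and large deviation for Brownian motion on some affine nested fractals, \emph{Publ. Res. Inst. Math. Sci.} 33 (1997).
\bibitem[MS]{MS} M. Murugan, L. Saloff-Coste, Davies' method for anomalous diffusions, \emph{Proc. Amer. Math. Soc.} 145 (2017).
\bibitem[Nod]{Nod} H. Noda, A short time asymptotic behavior of the Brownian motion on scale irregular Sierpinski gaskets, \emph{J. Math. Sci. Univ. Tokyo} 18 (2011).
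\bibitem[Nor]{Nor} J. R. Norris, Heat kernel asymptotics and the distance function in Lipschitz Riemannian manifolds, \emph{Acta Math.} 179 (1997).
\bibitem[Rue]{Rue} J. Rue\ss, A variational formula for the Lyapunov exponent of Brownian motion in stationary ergodic potential, arXiv:1308.4351.
\bibitem[Sch]{Sch} C. Schroeder, Green's functions for the Schr\"odinger operator with periodic potential, \emph{J. Funct. Anal.} 77 (1988).
\bibitem[Szn]{Szn} A.-S. Sznitman, \emph{Brownian motion, obstacles and random media}, Springer, 1998.
\bibitem[Var]{Var} S. R. S. Varadhan, On the behavior of the fundamental solution of the heat equation with variable coefficients, \emph{Comm. Pure Appl. Math.} 20 (1967).
\end{thebibliography}
\end{document}
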